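\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{assumptions}{Assumptions}
\newtheorem*{deff*}{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{es}[thm]{Example}

\newcommand*{\zz}{\mathbb{Z}}
\newcommand*{\qq}{\mathbb{Q}}
\newcommand*{\rr}{\mathbb{R}}
\newcommand*{\ff}{\mathbb{F}}
\newcommand*{\nn}{\mathbb{Z}_{\geqslant 0}}
\newcommand*{\ooo}{\mathcal{O}}
\newcommand*{\mm}{\mathfrak{m}}
\newcommand*{\fn}{\mathfrak{n}}
\newcommand*{\fa}{\mathfrak{a}}
\newcommand*{\fp}{\mathfrak{p}}
\newcommand*{\abs}[1]{\lvert #1 \rvert}
\newcommand*{\defeq}{\coloneqq}
\DeclareMathOperator{\SL}{SL}
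\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\defect}{def}

\title{Finitely generated admissible \texorpdfstring{mod-$p$}{mod-p} representations of infinite length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Emerton conjectured that an admissible smooth mod-$p$ representation of a $p$-adic reductive group has finite length as soon as it is finitely generated. He proved this for tori and for $\GL_2(\qq_p)$.

We show that the conjecture is false. If $F$ is the unramified extension of $\qq_p$ of degree $f \geqslant 2$ and $p$ is large, it fails for $\GL_2(F)$, and in fact for every split reductive group over $F$ that is not a torus. The counterexamples lie inside generic extensions of a Hecke eigenspace by a patched space of automorphic forms. To analyse these extensions we prove two local results: a rank approximation theorem for admissible representations, and an estimate for the overlap of the filtrations attached to two adjacent vertices of the Bruhat--Tits tree.
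\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context}

Let $F$ be a finite extension of $\qq_p$, and let $G$ be the group of $F$-points of a connected reductive group. A smooth representation of $G$ is \emph{admissible} if every open subgroup fixes only a finite-dimensional subspace. For complex coefficients, a classical theorem of Howe says that finitely generated admissible representations have finite length.

Now let the coefficient field $k$ be finite of characteristic $p$. Emerton \cite[Conjecture 2.3.7]{Em} conjectured that the following conditions on a smooth representation $V$ of $G$ are equivalent:
\begin{enumerate}[label=(\alph*)]
\item $V$ is admissible and of finite length;
\item $V$ is admissible and finitely generated;
\item $V$ is of finite length, and the centre of $G$ acts on it through a finite-dimensional algebra.
\end{enumerate}
Condition (a) implies the other two, and Emerton proved the converses for tori and for $\GL_2(\qq_p)$ \cite[Theorem 2.3.8]{Em}.

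The implication (c)$\Rightarrow$(a) was disproved by Le \cite{Le}, who constructed irreducible representations that are not admissible. Such representations are now known for many groups (see \cite{GLS, LS, Huang}). They do not decide the implication (b)$\Rightarrow$(a), which to our knowledge has remained open. This implication says that every admissible representation is the union of its subrepresentations of finite length, a property that is basic to the block theory of $\GL_2(\qq_p)$.

The results obtained so far have been positive. For $\GL_2(F)$ with $F$ unramified, Hu--Wang \cite{HW} proved that certain Hecke eigenspaces in mod-$p$ cohomology are finitely generated, and that they have length $3$ when $F$ is quadratic. Breuil--Herzig--Hu--Morra--Schraen \cite{BHHMS2} then proved finite length in all degrees, under genericity assumptions. Timmins \cite{Tim} proved that, for $F \neq \qq_p$, every admissible representation of $\GL_n(F)$ with a central character and of Gelfand--Kirillov dimension $2$ has finite length.

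Admissible representations are artinian, so (b)$\Rightarrow$(a) would be formal if the irreducible ones were finitely presented. Schraen \cite{Sch} and Wu \cite{Wu} showed that supersingular representations of $\GL_2(F)$ are not finitely presented when $F \neq \qq_p$. This removes the obvious proof but does not by itself give a counterexample. One has to deform infinitely many relations in a way that creates infinitely many new constituents, while keeping the spaces of invariants finite-dimensional.

\subsection{Main results}

We disprove the implication (b)$\Rightarrow$(a).

\begin{thm*}[Theorem \ref{thmSplit}]
Let $f \geqslant 2$, let $p$ be sufficiently large, and let $F$ be the unramified extension of $\qq_p$ of degree $f$. Let $\mathbf{G}$ be a split connected reductive group over $F$ that is not a torus, for example $\GL_n$ with $n \geqslant 2$. Over every field of characteristic $p$, the group $\mathbf{G}(F)$ has a finitely generated admissible representation of infinite length.
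\end{thm*}

Our local arguments need only $p \geqslant 5$. The further restriction on $p$ comes from the genericity hypothesis in \cite{HW}, whose results we use.

The essential case is $G = \SL_2(F)/\{\pm 1\}$. This group is the amalgam of two maximal compact subgroups $K_0$ and $K_1$ along an Iwahori subgroup $I$, which has index $q+1$ in both, where $q = p^f$.

In \S\ref{secKernel} we study the action of the Iwasawa algebra $\Lambda(H)$ of an open uniform subgroup $H$. Let $\mm$ be its maximal ideal. If $\pi$ is admissible, then $\dim \pi[\mm^j]$ grows like $j^{\delta(\pi)}$, where $\delta(\pi)$ is the Gelfand--Kirillov dimension.

\begin{prop*}[Proposition \ref{propKernel}]
Let $\pi$ be an infinite-dimensional admissible representation of $G$, and let $a \in \Lambda(H)$ be non-zero. The kernel of $a$ on $\pi[\mm^j]$ has dimension $o(j^{\delta(\pi)})$.
\end{prop*}

As a consequence, if $Q$ is a large finite-dimensional piece of $\pi$ and $Y$ is admissible, then $\dim \Hom_H(Q,Y)$ is, to leading order, the product of $\dim Q$ and the rank of the dual of $Y$ (Proposition \ref{propRank}).

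In \S\ref{secDefect} we consider \emph{diagrams} in $\pi$. These are triples of finite-dimensional subspaces $D_0$, $D_1$ and $D_I \subseteq D_0 \cap D_1$, stable under $K_0$, $K_1$ and $I$ respectively. The \emph{defect} of a diagram is
\[
(q+1)\dim D_I - \dim D_0 - \dim D_1.
\]
We take for $\pi$ a Hecke eigenspace studied in \cite{HW}. It is finitely generated, it satisfies $\delta(\pi) = f$, and it lies in a patched representation $\Omega$ that is injective over $I$.

\begin{prop*}[Proposition \ref{propDefect}]
Assume that $f \geqslant 2$. There is $\varepsilon > 0$ such that, for all large $j$, the representation $\pi$ contains a diagram of level $j$ and of defect at least $\varepsilon j^f$.
\end{prop*}

Here ``level $j$'' means that $D_i$ is killed by the $j$\textsuperscript{th} power of the maximal ideal attached to the first congruence subgroup of $K_i$.

In \S\ref{secMain} we combine the two propositions. Every $\psi$ in the compact group $\Hom_I(\pi,\Omega)$ defines an extension $E_\psi$ of $\pi$ by $\Omega$, which is admissible by construction. The defect gives a lower bound for the number of conditions that $\psi$ must satisfy if $E_\psi$ is to split modulo a given proper subrepresentation of $\Omega$.

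\begin{thm*}[Theorem \ref{thmMain}]
Assume that $f \geqslant 2$. For almost every $\psi$, every subrepresentation of $E_\psi$ that surjects onto $\pi$ has infinite length.
\end{thm*}

Lifting a finite set of generators of $\pi$ to $E_\psi$ then gives the counterexample.

\subsection{Relation to earlier work}

One step of our proof resembles the method by which Bodon \cite{Bod} proves finite generation of the pro-$p$ Iwahori--Hecke Ext-algebra in rank one. He compares the two maps attached to an intersection of conjugate subgroups, one factor of an Iwahori decomposition at a time, and finds that each root subgroup is left undisturbed by one of the two maps \cite[Lemma 3.2]{Bod}. Lazard's theory of uniform groups then reduces his problem to a computation with ordered monomials in the two root subgroups and the torus \cite[Proposition 4.8]{Bod}. In Lemmas \ref{lmmMonomials} and \ref{lmmCount} we make a similar comparison for the two ends of an edge of the tree, with Iwasawa algebras in place of cohomology rings. This is the step that distinguishes $\qq_p$ from its extensions.

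The use of diagrams and amalgams to construct mod-$p$ representations is due to Pa\v{s}k\={u}nas \cite{Pas} and Breuil--Pa\v{s}k\={u}nas \cite{BP}. Proposition \ref{propKernel} is an analogue of a theorem of Harris on the growth of coinvariants (see \cite{BLLS}). Its proof uses an argument of Stafford \cite{Sta} on generators of faithful torsion modules, whose relevance to rank functions was observed by Jaikin-Zapirain--L\'opez-\'Alvarez \cite{JL}. The faithfulness that we need builds on a theorem of Hu--Morra--Schraen \cite{HMS} for the unipotent subgroup. A related faithfulness theorem in characteristic $0$ is due to Ardakov--Wadsley \cite{AW}.

\section{Setting and background}

\subsection{Notation and assumptions}

Let $p \geqslant 5$, and let $F$ be the unramified extension of $\qq_p$ of degree $f \geqslant 1$, with ring of integers $\ooo$. We put $q \defeq p^f$ and $d \defeq 3f$. From now on
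\[
G \defeq \SL_2(F)/\{\pm 1\}.
\]
This is a $p$-adic Lie group of dimension $d$.

Let $k$ be a finite field of characteristic $p$. Representations are smooth and, except in Theorem \ref{thmSplit}, have coefficients in $k$. We write $\dim$ for $\dim_k$ and $V^\vee$ for the linear dual of $V$. If $\fa$ is a set of operators on $V$, then $V[\fa]$ is their common kernel. The symbols $O$ and $o$ refer to the limit $j \to \infty$.

\subsection{The amalgam and the Iwahori decomposition}\label{subsecAmalgam}

We denote by $n(b)$, $t(s)$ and $\overline{n}(c)$ the images in $G$ of
\[
\begin{pmatrix} 1 & b \\ 0 & 1 \end{pmatrix},
\qquad
\begin{pmatrix} s & 0 \\ 0 & s^{-1} \end{pmatrix},
\qquad
\begin{pmatrix} 1 & 0 \\ c & 1 \end{pmatrix}.
\]
Let $K_0$ be the image of $\SL_2(\ooo)$, let $K_1$ be the image of $\begin{psmallmatrix} \ooo & p^{-1}\ooo \\ p\ooo & \ooo \end{psmallmatrix} \cap \SL_2(F)$, and let $I \defeq K_0 \cap K_1$. One has $[K_i : I] = q+1$ and, by Ihara's theorem \cite[Chapter II, \S1.4]{Serre},
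\begin{equation}\label{eqAmalgam}
G = K_0 \ast_I K_1.
\end{equation}

Let $I^+$ be the pro-$p$ Sylow subgroup of $I$, let $H_i$ be the first congruence subgroup of $K_i$, and for $r \geqslant 1$ let $U_r$ be the $r$\textsuperscript{th} congruence subgroup of $K_0$. These groups have the following Iwahori decompositions, in which the product map is a homeomorphism:
\begin{equation}\label{eqIwahori}
\begin{aligned}
I^+ &= n(\ooo) \cdot t(1+p\ooo) \cdot \overline{n}(p\ooo), \\
H_0 &= n(p\ooo) \cdot t(1+p\ooo) \cdot \overline{n}(p\ooo), \\
H_1 &= n(\ooo) \cdot t(1+p\ooo) \cdot \overline{n}(p^2\ooo), \\
U_r &= n(p^r\ooo) \cdot t(1+p^r\ooo) \cdot \overline{n}(p^r\ooo).
\end{aligned}
\end{equation}
The groups $H_i$ and $U_r$ are uniform. The group $H_i$ is normal in $K_i$ and has index $q$ in $I^+$.

\subsection{A few results on Iwasawa algebras}\label{subsecIwasawa}

For a profinite group $C$ let $\Lambda(C) \defeq k[[C]]$. We also view its elements as $k$-valued measures on $C$. Smooth representations of $C$ are left $\Lambda(C)$-modules, and their duals are right modules.

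Let $H \subseteq G$ be open and uniform, and let $\mm$ be the maximal ideal of $\Lambda(H)$. For $H = H_i$ we write $\mm_i$. We recall the following facts from Lazard's theory (see \cite[\S7.4]{DDMS}). The ring $\Lambda(H)$ is a noetherian domain, and its $\mm$-adic graded ring is a polynomial ring in $d$ variables. If $g_1, \dots, g_d$ generate $H$ topologically, then
\begin{equation}\label{eqLazard}
(g_1-1)^{a_1} \cdots (g_d-1)^{a_d}, \qquad a_1 + \dots + a_d \geqslant j,
\end{equation}
is a topological basis of $\mm^j$.

A representation $V$ of a group containing $H$ as an open subgroup is admissible if and only if $V^\vee$ is finitely generated over $\Lambda(H)$. Hence admissible representations are artinian, and their subquotients are admissible. If $V \neq 0$ is admissible, then $\dim V[\mm^j]$ is a polynomial in $j$ for large $j$, with leading term
\[
e(V) \, j^{\delta(V)} / \delta(V)!
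\]
for a positive integer $e(V)$. The degree $\delta(V) \leqslant d$ is the \emph{Gelfand--Kirillov dimension}, and it does not depend on $H$. It is zero if and only if $V$ is finite-dimensional. We put $\delta(0) \defeq -\infty$. For an exact sequence $0 \to V' \to V \to V'' \to 0$, one has $\delta(V) = \max\{\delta(V'), \delta(V'')\}$, and the coefficients of $j^{\delta(V)}$ in the three polynomials are additive. For this dimension theory see \cite[\S5]{ABsurvey}.

Let $C \subseteq G$ be compact and open, let $H \subseteq C$, and let $V$ be an admissible representation of $C$. We define
\[
\rk_C(V) \defeq \frac{\text{rank of $V^\vee$ over $\Lambda(H)$}}{[C:H]}.
\]
This number is independent of $H$ and additive in exact sequences. For $C' \subseteq C$ open, one has $\rk_{C'}(V) = [C:C'] \rk_C(V)$.

\begin{lmm}\label{lmmIsogeny}
Assume that $H$ is normal in $C$. Let $M$ be a finitely generated right $\Lambda(C)$-module of rank $\rho$ over $\Lambda(H)$. There are homomorphisms in both directions between $M^{\oplus [C:H]}$ and $\Lambda(C)^{\oplus \rho}$ whose cokernels are torsion over $\Lambda(H)$.
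\end{lmm}

\begin{proof}
Open subgroups of $G$ have trivial centralizer, so $C$ has no non-trivial finite normal subgroup. By \cite[Theorem A]{AB}, the ring $\Lambda(C)$ is therefore prime. It is a crossed product of $\Lambda(H)$ with $C/H$, so $\Lambda(H) \smallsetminus \{0\}$ is a two-sided Ore set of regular elements in it. The localization is prime and finite-dimensional over the skew field of fractions of $\Lambda(H)$, hence simple artinian. The two modules in the statement have the same rank, so their localizations are isomorphic. Clearing denominators in an isomorphism and in its inverse gives the required maps.
\end{proof}

We will also use the following theorem.

\begin{thm}[Hu--Morra--Schraen \cite{HMS}]\label{thmHMS}
A non-zero ideal of $\Lambda(\ooo)$ that is stable under an open subgroup of $\ooo^\times$ is open.
\end{thm}

The case of an open subgroup follows from the case of $\ooo^\times$ by intersecting the finitely many conjugates of the ideal.

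\subsection{The patched representation}\label{subsecPatched}

The next theorem collects all the global input that we need.

\begin{thm}[Hu--Wang \cite{HW}]\label{thmHW}
Fix $f$, and let $p$ and then $k$ be sufficiently large. There exist a commutative complete local noetherian $k$-algebra $(R,\fn)$ with residue field $k$, and an admissible representation $\Omega$ of $G$ on which $R$ acts by $G$-endomorphisms, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The module $\Omega^\vee$ is free over $\Lambda(I^+)$, of finite rank $h \geqslant 1$.
\item The module $\Omega^\vee$ is flat over $R$.
\item The representation $\pi \defeq \Omega[\fn]$ is finitely generated, and $\delta(\pi) = f$.
\end{enumerate}
\end{thm}

We explain how this formulation is obtained from \cite{HW}. Choose a reducible non-split two-dimensional mod-$p$ representation $\overline{\rho}$ of the absolute Galois group of $F$ that satisfies the genericity hypothesis made there. Realize it, up to unramified twist, at the places above $p$ of a modular Galois representation of a totally real field, as in \cite[Appendix A]{GK}.

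Patching gives a local homomorphism $S_\infty \to R_\infty$ of complete local noetherian rings and an $R_\infty$-module $M_\infty$ with a commuting action of $\GL_2(F)$. The centre acts through a fixed character, and $M_\infty$ is finite free over $S_\infty[[I^+]]$. The fibre of $M_\infty$ at the closed point of $R_\infty$ is the dual of a Hecke eigenspace $\pi$. The main results of \cite{HW} are that $\pi$ has Gelfand--Kirillov dimension $f$, that $M_\infty$ is flat over $R_\infty$, and that $\pi$ is generated over $\GL_2(F)$ by its invariants under the first congruence subgroup. The first two of these build on \cite{BHHMS1} and \cite{GN}.

We take for $R$ and $\Omega^\vee$ the quotients of $R_\infty$ and $M_\infty$ by the maximal ideal of $S_\infty$. The centre and $\SL_2(F)$ generate a subgroup of finite index in $\GL_2(F)$, so $\pi$ remains finitely generated over $\SL_2(F)$. Finally, $-1$ acts by a sign determined by $\det \overline{\rho}$. Changing one of the inertial exponents of $\overline{\rho}$ by $1$ changes this sign, so we may assume that the action factors through $G$.

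Since $[I:I^+]$ is prime to $p$, property (i) implies that $\Omega$ is an injective representation of $I$.

\section{Non-zero elements of the Iwasawa algebra have small kernels}\label{secKernel}

The goal of this section is Proposition \ref{propKernel}, together with its consequence, Proposition \ref{propRank}. Theorem \ref{thmHW} is not used here, and $f$ is arbitrary. We begin with three lemmas on faithfulness. In the first one, $U_r$ acts on $p^r\ooo$ by fractional linear transformations.

\begin{lmm}\label{lmmPush}
Let $\mu \in \Lambda(U_r)$ be non-zero. There exists $\xi \in p^r\ooo$ such that the push-forward of $\mu$ along the map $U_r \to \ooo$, $g \mapsto g \cdot \xi$, is non-zero.
\end{lmm}

\begin{proof}
For $g = n(b)\,t(s)\,\overline{n}(-c) \in U_r$ one has
\begin{equation}\label{eqJet}
g \cdot \xi = b + \frac{s^2 \xi}{1 - c\xi} \equiv b + s^2 \xi + s^2 c\, \xi^2 \pmod{\xi^3 \ooo}.
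\end{equation}
The map $U_r \to \ooo^3$, $g \mapsto (b, s^2, s^2c)$, is continuous and injective. So the push-forward $\nu$ of $\mu$ along it is non-zero.

A $\zz_p$-basis of $\ooo$ identifies $\Lambda(\ooo)$ with $k[[X]]$ and $\Lambda(\ooo^3)$ with $k[[X,Y,Z]]$, where each letter stands for $f$ variables. Let $P \geqslant p^r$ be a power of $p$, and take $\xi = P$. By \eqref{eqJet}, the push-forward of $\mu$ along $g \mapsto g \cdot \xi$ has image
\[
\nu(X, X^P, X^{P^2}) \qquad \text{in} \qquad k[\ooo/P^3\ooo] = k[[X]]/(X_1^{P^3}, \dots, X_f^{P^3}).
\]

Among the monomials $X^\alpha Y^\beta Z^\gamma$ occurring in $\nu$, consider those for which the triple of total degrees $(\abs{\gamma}, \abs{\beta}, \abs{\alpha})$ takes its lexicographically least value $(c_0, b_0, a_0)$. Choose $P > \max\{a_0, b_0, c_0\}$. By uniqueness of expansions in base $P$, the substitution sends these monomials to distinct monomials, all of degree
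\[
a_0 + b_0 P + c_0 P^2 < P^3.
\]
Every other monomial of $\nu$ is sent to a monomial of larger degree. Hence the image is non-zero.
\end{proof}

\begin{lmm}\label{lmmFaithful}
Let $W$ be an infinite-dimensional admissible representation of $G$. For all large $r$, the ring $\Lambda(U_r)$ acts faithfully on $W$.
\end{lmm}

\begin{proof}
The action of $G$ on $W$ is non-trivial, and the conjugates of $n(F)$ generate $G$. So there is a vector $v \in W$ that is not fixed by $n(F)$. Let $r$ be such that $U_r$ fixes $v$. For $m \geqslant 0$ put $v_m \defeq t(p)^m v$. All these vectors are fixed by $t(1+p^r\ooo)\,\overline{n}(p^r\ooo)$, and therefore
\begin{equation}\label{eqOrbit}
g v_m = n(g \cdot 0)\, v_m \qquad \text{for all $g \in U_r$.}
\end{equation}

Let $J \subseteq \Lambda(n(p^r\ooo))$ be the common annihilator of the $v_m$. It is stable under conjugation by $t(1+p^r\ooo)$. If it were open, some group $n(p^l\ooo)$ would fix every $v_m$. Then $v$ would be fixed by $\bigcup_m n(p^{l-2m}\ooo) = n(F)$, which is not the case. Theorem \ref{thmHMS} now gives $J = 0$.

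Suppose that $\mu \in \Lambda(U_r)$ kills $W$, and let $\xi \in p^r\ooo$. Then $\mu\, n(\xi)\, v_m = 0$ for all $m$. By \eqref{eqOrbit}, the push-forward of $\mu$ along $g \mapsto n(g \cdot \xi)$ lies in $J$, and so it vanishes. Lemma \ref{lmmPush} shows that $\mu = 0$.
\end{proof}

\begin{lmm}\label{lmmIdeal}
Let $\pi$ be an infinite-dimensional admissible representation of $G$, let $H$ be an open uniform subgroup, and let $\fa$ be a non-zero two-sided ideal of $\Lambda(H)$. One has $\delta(\pi[\fa]) < \delta(\pi)$.
\end{lmm}

\begin{proof}
Put $\delta \defeq \delta(\pi) \geqslant 1$. Call a subspace $W \subseteq \pi$ \emph{unfaithful} if, for some open subgroup $H' \subseteq H$, it is stable under $H'$ and killed by a non-zero element $a \in \Lambda(H')$.

In this definition $H'$ may be replaced by any open subgroup $H'' \subseteq H'$. Indeed, $\Lambda(H')/\Lambda(H')a$ has rank zero over $\Lambda(H'')$, so $\Lambda(H')a$ contains a non-zero element of $\Lambda(H'')$. It follows that $G$-translates of unfaithful subspaces are unfaithful. So are finite sums: if $W_1$ and $W_2$ are stable under $H'$ and killed by $a_1$ and $a_2$, then $a_1a_2 \neq 0$ kills $W_1 + W_2$.

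Suppose that the lemma fails. Then there are unfaithful $H$-subrepresentations $W$ with $\delta(W) = \delta$. They satisfy $e(W) \leqslant e(\pi)$. Among those for which $e(W)$ is largest, choose one that is minimal for inclusion, as is possible because $\pi$ is artinian.

By minimality, $W$ has no non-zero $H$-quotient of Gelfand--Kirillov dimension less than $\delta$. The same holds for every open subgroup $H' \subseteq H$. To see this, we may assume that $H'$ is normal in $H$. If $W' \subseteq W$ is $H'$-stable and $\delta(W/W') < \delta$, then the $H$-quotient $W/\bigcap_{u \in H/H'} uW'$ also has Gelfand--Kirillov dimension less than $\delta$, so $W' = W$.

Now let $g \in G$, and put $W_g \defeq W + \sum_{u \in H} ugW$. The sum has only finitely many distinct terms, so $W_g$ is an unfaithful $H$-subrepresentation. The maximality of $e(W)$ gives $\delta(W_g/W) < \delta$. The image of $gW$ in $W_g/W$ is a quotient of $gW$ for the group $H \cap gHg^{-1}$. By the previous paragraph, transported by $g$, this image is zero. Thus $gW \subseteq W$.

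We have shown that $W$ is an infinite-dimensional unfaithful $G$-subrepresentation of $\pi$. This contradicts Lemma \ref{lmmFaithful}.
\end{proof}

\begin{prop}\label{propKernel}
Let $\pi$ be an infinite-dimensional admissible representation of $G$, let $H$ be an open uniform subgroup, and let $a \in \Lambda(H)$ be non-zero. The kernel of $a$ on $\pi[\mm^j]$ has dimension $o(j^{\delta(\pi)})$.
\end{prop}

\begin{proof}
Write $\Lambda \defeq \Lambda(H)$ and $\delta \defeq \delta(\pi)$. For a finitely generated left $\Lambda$-module $M$, put
\[
\kappa_M(j) \defeq \dim \Hom_\Lambda(M, \pi[\mm^j]).
\]
For an exact sequence $M' \to M \to M'' \to 0$ one has $\kappa_M \leqslant \kappa_{M'} + \kappa_{M''}$. Call $M$ \emph{negligible} if $\kappa_M(j) = o(j^\delta)$. We prove that every finitely generated torsion module is negligible. The proposition is the case $M = \Lambda/\Lambda a$.

Let $M$ be a counterexample. Since $M$ is noetherian, we may replace it by a quotient and assume that all its proper quotients are negligible.

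Suppose first that the annihilator $\fa$ of $M$ is non-zero. Every homomorphism from $M$ to $\pi$ has image in $\pi[\fa]$. If $M$ has $l$ generators, it follows that
\[
\kappa_M(j) \leqslant l \cdot \dim \pi[\fa][\mm^j].
\]
This is $O(j^{\delta-1})$ by Lemma \ref{lmmIdeal}, a contradiction.

So $M$ is faithful. We choose elements $m_1, m_2, \ldots \in M$ recursively. Given $m_1, \dots, m_l$, let $L_l$ be their common annihilator, with $L_0 \defeq \Lambda$. This left ideal is non-zero because $M^{\oplus l}$ is torsion. By faithfulness we can choose $m_{l+1}$ with $L_l m_{l+1} \neq 0$.

Let $N_l$ be the cokernel of the map $\Lambda \to M^{\oplus l}$ that sends $1$ to $(m_1, \dots, m_l)$. There are exact sequences
\[
M / L_l m_{l+1} \longrightarrow N_{l+1} \longrightarrow N_l \longrightarrow 0.
\]
The first term is a proper quotient of $M$, so every $N_l$ is negligible, by induction on $l$. For each fixed $l$ we deduce that
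\[
l \cdot \kappa_M(j) \leqslant \kappa_\Lambda(j) + \kappa_{N_l}(j) = \frac{e(\pi)}{\delta!}\, j^\delta + o(j^\delta).
\]
Since $l$ is arbitrary, $M$ is negligible. This is again a contradiction.
\end{proof}

\begin{prop}\label{propRank}
Let $\pi$ be an infinite-dimensional admissible representation of $G$. Let $C$ be a compact open subgroup of $G$ and let $H$ be an open normal uniform subgroup of $C$. For all large $j$, let $Q_j \subseteq \pi[\mm^j]$ be a $C$-subrepresentation. For every admissible representation $Y$ of $C$ one has
\[
\dim \Hom_C(Q_j, Y) = \rk_C(Y) \cdot \dim Q_j + o(j^{\delta(\pi)}).
\]
\end{prop}

\begin{proof}
For a finitely generated right $\Lambda(C)$-module $M$, put
\[
\tau_M(j) \defeq \dim \big( M \otimes_{\Lambda(C)} Q_j \big).
\]
By duality, the left-hand side of the formula is $\tau_{Y^\vee}(j)$. Like $\kappa$, the function $\tau$ is subadditive on right exact sequences.

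Suppose that $M$ is torsion over $\Lambda(H)$. As a $\Lambda(H)$-module it is then a quotient of a finite sum $\bigoplus_i \Lambda(H)/a_i\Lambda(H)$ with all $a_i \neq 0$. Hence
\[
\tau_M(j) \leqslant \sum_i \dim (Q_j / a_i Q_j) = \sum_i \dim Q_j[a_i] = o(j^{\delta(\pi)}),
\]
by Proposition \ref{propKernel}.

Let $\rho$ be the rank of $Y^\vee$ over $\Lambda(H)$. We apply this estimate to the cokernels of the two maps of Lemma \ref{lmmIsogeny}, and obtain
\[
[C:H] \cdot \tau_{Y^\vee}(j) = \rho \cdot \dim Q_j + o(j^{\delta(\pi)}).
\]
Dividing by $[C:H]$ gives the result.
\end{proof}

\section{The Hecke eigenspace contains diagrams of large defect when \texorpdfstring{$F \neq \qq_p$}{F is not Qp}}\label{secDefect}

\begin{assumptions}
In this section and the next, $p$ and $k$ are large enough for Theorem \ref{thmHW} to hold, and $R$, $\fn$, $\Omega$, $h$ and $\pi$ are as in that theorem.
\end{assumptions}

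\begin{deff*}
Let $V$ be a representation of $G$. A \emph{diagram} in $V$ is a triple $D = (D_0, D_1, D_I)$ of finite-dimensional subspaces of $V$, stable under $K_0$, $K_1$ and $I$ respectively, with $D_I \subseteq D_0 \cap D_1$. It has \emph{level $j$} if $D_i \subseteq V[\mm_i^j]$ for $i = 0,1$. Its \emph{defect} is
\[
\defect(D) \defeq (q+1)\dim D_I - \dim D_0 - \dim D_1.
\]
\end{deff*}

We first estimate the defect of the largest diagram of level $j$ in $\Omega$, namely
\[
\Omega(j) \defeq \big( \Omega[\mm_0^j],\ \Omega[\mm_1^j],\ \Omega[\mm_0^j] \cap \Omega[\mm_1^j] \big).
\]
Afterwards we use the action of $R$ to cut this diagram into pieces that lie in $\pi$.

Each of the three factors of $I^+$ in \eqref{eqIwahori} is isomorphic to $\zz_p^f$. Choose a basis of each factor, and subtract $1$ from the basis elements. This gives elements
\[
x_1, \dots, x_f, \qquad y_1, \dots, y_f, \qquad z_1, \dots, z_f
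\]
of $\Lambda(I^+)$, belonging to $n(\ooo)$, $t(1+p\ooo)$ and $\overline{n}(p\ooo)$ respectively. The ordered monomials $x^a y^b z^c$, with $a,b,c \in \nn^f$, form a topological basis of $\Lambda(I^+)$. We write $\abs{a}$ for the sum of the entries of $a$, and we take $\lfloor a/p \rfloor$ entry by entry.

The next lemma shows that this one basis is adapted to the filtrations at both vertices. Each root subgroup keeps its full weight at one vertex and has its weight divided by $p$ at the other.

\begin{lmm}\label{lmmMonomials}
The ideal $\Lambda(I^+)\mm_0^j$ has as a topological basis the monomials $x^a y^b z^c$ with
\[
\abs{\lfloor a/p \rfloor} + \abs{b} + \abs{c} \geqslant j.
\]
The ideal $\Lambda(I^+)\mm_1^j$ has as a topological basis those with
\[
\abs{a} + \abs{b} + \abs{\lfloor c/p \rfloor} \geqslant j.
\]
\end{lmm}

\begin{proof}
One has $g^p - 1 = (g-1)^p$ for all $g \in I^+$. By \eqref{eqIwahori} and \eqref{eqLazard}, the monomials $x^{pa'} y^b z^c$ with $\abs{a'} + \abs{b} + \abs{c} \geqslant j$ therefore form a topological basis of $\mm_0^j$. Moreover, $\Lambda(I^+)$ is a free right $\Lambda(H_0)$-module on the $x^{a''}$ with $a'' \in \{0, \dots, p-1\}^f$. Writing $a = a'' + pa'$ gives the first claim.

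In the same way, the monomials $x^a y^b z^{pc'}$ with $\abs{a} + \abs{b} + \abs{c'} \geqslant j$ form a topological basis of $\mm_1^j$, and $\Lambda(I^+)$ is a free left $\Lambda(H_1)$-module on the $z^{c''}$ with $c'' \in \{0, \dots, p-1\}^f$. This describes $\mm_1^j\Lambda(I^+)$, which equals $\Lambda(I^+)\mm_1^j$ because $H_1$ is normal in $I^+$.
\end{proof}

\begin{lmm}\label{lmmCount}
Assume that $f \geqslant 2$. There is $\varepsilon' > 0$ such that $\defect(\Omega(j)) \geqslant \varepsilon' j^{3f}$ for all large $j$.
\end{lmm}

\begin{proof}
The module $\Omega^\vee$ is free of rank $hq$ over $\Lambda(H_i)$. Hence, for $i = 0,1$,
\begin{equation}\label{eqVertex}
\dim \Omega[\mm_i^j] = hq \binom{j+d-1}{d} = hq\, \frac{j^d}{d!} + O(j^{d-1}).
\end{equation}

The dual of $\Omega[\mm_0^j] \cap \Omega[\mm_1^j]$ is the sum of $h$ copies of
\[
\Lambda(I^+) \big/ \big( \Lambda(I^+)\mm_0^j + \Lambda(I^+)\mm_1^j \big).
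\]
By Lemma \ref{lmmMonomials}, the dimension of this quotient is the number of triples $(a,b,c)$ such that
\begin{equation}\label{eqRegion}
\abs{\lfloor a/p \rfloor} + \abs{b} + \abs{c} < j
\qquad \text{and} \qquad
\abs{a} + \abs{b} + \abs{\lfloor c/p \rfloor} < j.
\end{equation}
Put $\theta \defeq p/(p+1)$. Both inequalities hold if $\abs{a}$ and $\abs{c}$ are less than $\theta(j - \abs{b})$. The subset of $\rr_{\geqslant 0}^{3f}$ defined by this condition is stable under decreasing the coordinates. So its number of integral points is at least its volume, which is
\[
\int_0^j \frac{s^{f-1}}{(f-1)!} \left( \frac{\theta^f (j-s)^f}{f!} \right)^{2} \mathrm{d}s
= \theta^{2f} \binom{2f}{f} \frac{j^d}{d!}.
\]
Together with \eqref{eqVertex}, this gives
\[
\defect(\Omega(j)) \geqslant hq \left( \theta^{2f} \binom{2f}{f} - 2 \right) \frac{j^d}{d!} + O(j^{d-1}).
\]

It remains to see that $\theta^{2f}\binom{2f}{f} > 2$. Since $p \geqslant 5$, one has $\theta \geqslant 5/6$. For $f = 2$ the expression is at least $6 \cdot (5/6)^4 > 2$. Passing from $f \geqslant 2$ to $f+1$ multiplies it by $\theta^2 (4f+2)/(f+1) > 1$.
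\end{proof}

\begin{es}\label{esQp}
The lemma fails for $F = \qq_p$. In that case, for fixed $b$, the inequalities \eqref{eqRegion} describe up to rounding the quadrilateral with vertices $(0,0)$, $(s,0)$, $(\theta s, \theta s)$ and $(0,s)$, where $s = j-b$. Its area is $\theta s^2$. Hence
\[
\defect(\Omega(j)) = h \left( (p+1)\,\theta\, \frac{j^3}{3} - 2p\, \frac{j^3}{6} \right) + O(j^2) = O(j^2).
\]
The leading terms cancel exactly, in agreement with Emerton's theorem for $\GL_2(\qq_p)$.
\end{es}

\begin{lmm}\label{lmmHecke}
The following facts hold.
\begin{enumerate}[label=(\roman*)]
\item The Krull dimension of $R$ is at most $2f$.
\item There is $N \geqslant 1$ such that $\fn^{Nj}$ kills $\Omega[\mm_i^j]$ for all $j$ and for $i = 0,1$.
\end{enumerate}
\end{lmm}

\begin{proof}
(i) Let $\fp_0 \subsetneq \dots \subsetneq \fp_s = \fn$ be a chain of prime ideals. Each $\Omega[\fp_l]$ contains $\pi$, so it is non-zero. By flatness, an element of $\fp_{l+1} \smallsetminus \fp_l$ acts injectively on $\Omega^\vee/\fp_l\Omega^\vee$, and hence surjectively on $\Omega[\fp_l]$. By additivity of leading coefficients, its kernel there has smaller Gelfand--Kirillov dimension. This kernel contains $\Omega[\fp_{l+1}]$, so $\delta(\Omega[\fp_{l+1}]) < \delta(\Omega[\fp_l])$. We conclude that $s \leqslant d - \delta(\pi) = 2f$.

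(ii) The spaces $\Omega[\mm_0]$ and $\Omega[\mm_1]$ are finite $R$-modules, so some power $\fn^N$ kills both. If $v \in \Omega[\mm_i^j]$, then $\mm_i^{j-1} v \subseteq \Omega[\mm_i]$, and therefore $\fn^N v \subseteq \Omega[\mm_i^{j-1}]$. The claim follows by induction on $j$.
\end{proof}

\begin{prop}\label{propDefect}
Assume that $f \geqslant 2$. There is $\varepsilon > 0$ such that, for all large $j$, the representation $\pi$ contains a diagram of level $j$ and of defect at least $\varepsilon j^f$.
\end{prop}

\begin{proof}
Let $N$ be as in Lemma \ref{lmmHecke}. Choose a chain of ideals
\[
R = \fa_0 \supsetneq \fa_1 \supsetneq \dots \supsetneq \fa_L = \fn^{Nj}
\]
with simple successive quotients. By Lemma \ref{lmmHecke}(i), one has $L = O(j^{2f})$. For $0 \leqslant l < L$ choose $u_l \in \fa_l \smallsetminus \fa_{l+1}$. Then
\[
\fa_l = \fa_{l+1} + R u_l \qquad \text{and} \qquad \fn u_l \subseteq \fa_{l+1}.
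\]

Let $W$ be any of the three components of $\Omega(j)$. It is an $R$-module killed by $\fa_L$. Multiplication by $u_l$ maps $W[\fa_{l+1}]$ into $W[\fn] = W \cap \pi$, with kernel $W[\fa_l]$. Consequently
\[
\dim W = \sum_{l=0}^{L-1} \dim \big( u_l W[\fa_{l+1}] \big).
\]

For fixed $l$, the three spaces $u_l W[\fa_{l+1}]$ form a diagram $D^{(l)}$ of level $j$ in $\pi$, because the action of $R$ commutes with that of $G$. The last formula and Lemma \ref{lmmCount} give
\[
\sum_{l=0}^{L-1} \defect(D^{(l)}) = \defect(\Omega(j)) \geqslant \varepsilon' j^{3f}.
\]
One of the $O(j^{2f})$ summands is therefore at least $\varepsilon j^f$, for a constant $\varepsilon > 0$ independent of $j$.
\end{proof}

\section{Finitely generated admissible representations need not have finite length}\label{secMain}

\subsection{A family of extensions}

The space $\Hom_I(\pi,\Omega)$ is the inverse limit of the finite groups $\Hom_I(Q,\Omega)$, where $Q$ runs over the finite-dimensional $I$-subrepresentations of $\pi$. We give this compact group its Haar probability measure.

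Let $\psi \in \Hom_I(\pi,\Omega)$, and let $\Psi$ be the automorphism $(w,v) \mapsto (w + \psi(v), v)$ of $\Omega \oplus \pi$. We let $K_0$ act on this space diagonally, and we let $K_1$ act by the conjugate $\Psi g \Psi^{-1}$ of the diagonal action. The two actions agree on $I$. By \eqref{eqAmalgam} they define a representation $E_\psi$ of $G$, which sits in an exact sequence
\[
0 \longrightarrow \Omega \longrightarrow E_\psi \longrightarrow \pi \longrightarrow 0.
\]
It is smooth and admissible, because its restriction to $K_0$ is $\Omega \oplus \pi$.

Let $X$ be a $G$-subrepresentation of $\Omega$, and write $\overline{\psi}$ for the composite of $\psi$ with $\Omega \to \Omega/X$. We define
\[
S_X \defeq \big\{ \psi \in \Hom_I(\pi,\Omega) \;\big|\; \overline{\psi} \in \Hom_{K_0}(\pi, \Omega/X) + \Hom_{K_1}(\pi, \Omega/X) \big\}.
\]

\begin{lmm}\label{lmmSplit}
Assume that $E_\psi$ has a subrepresentation $V$ that surjects onto $\pi$ and satisfies $V \cap \Omega \subseteq X$. Then $\psi \in S_X$.
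\end{lmm}

\begin{proof}
The map $(V+X)/X \to \pi$ is an isomorphism. Its inverse is a $G$-equivariant section $v \mapsto (\sigma(v), v)$ of $E_\psi/X \to \pi$. Equivariance under $K_0$ says that $\sigma$ is $K_0$-equivariant. Equivariance under $K_1$ says that $\sigma - \overline{\psi}$ is $K_1$-equivariant. Since $\overline{\psi} = \sigma - (\sigma - \overline{\psi})$, the claim follows.
\end{proof}

\begin{prop}\label{propNull}
Assume that $f \geqslant 2$. For every proper subrepresentation $X$ of $\Omega$, the set $S_X$ has measure zero.
\end{prop}

\begin{proof}
Put $Y \defeq \Omega/X$ and $\rho \defeq \rk_{K_0}(Y)$. The module $Y^\vee$ is a non-zero submodule of the free $\Lambda(H_0)$-module $\Omega^\vee$, so $\rho > 0$. One has $\rk_I(Y) = (q+1)\rho$ and $\rk_{K_1}(Y) = \rho$.

For large $j$, let $D = (D_0, D_1, D_I)$ be a diagram of level $j$ in $\pi$ as in Proposition \ref{propDefect}. We omit $j$ from the notation. Consider two subspaces of $\Hom_I(D_I, Y)$:
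\begin{itemize}
\item the image $A$ of the map $\Hom_I(\pi,\Omega) \to \Hom_I(D_I, Y)$, $\psi \mapsto \overline{\psi}|_{D_I}$;
\item the sum $B$ of the images of $\Hom_{K_0}(D_0, Y)$ and $\Hom_{K_1}(D_1, Y)$ under restriction.
\end{itemize}
The preimage of $B$ in $\Hom_I(\pi,\Omega)$ is an open subspace containing $S_X$. Its codimension is at least $\dim A - \dim B$. It thus suffices to show that this difference tends to infinity with $j$.

Since $\Omega$ is injective over $I$, every $I$-equivariant map $D_I \to \Omega$ extends to $\pi$. Hence
\[
A \cong \Hom_I(D_I, \Omega) / \Hom_I(D_I, X).
\]
We apply Proposition \ref{propRank} to $\Omega$ and to $X$, with $(C,H) = (I,H_0)$. As $\delta(\pi) = f$ and the rank is additive, we obtain
\[
\dim A = (q+1)\rho \cdot \dim D_I + o(j^f).
\]
The same proposition, applied to $Y$ with $(C,H) = (K_i,H_i)$, gives
\[
\dim B \leqslant \rho \cdot (\dim D_0 + \dim D_1) + o(j^f).
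\]
Therefore
\[
\dim A - \dim B \geqslant \rho \cdot \defect(D) + o(j^f) \geqslant \rho\, \varepsilon j^f + o(j^f),
\]
and this tends to infinity.
\end{proof}

\subsection{First main result: the case of rank one}

\begin{thm}\label{thmMain}
Assume that $f \geqslant 2$. For almost every $\psi \in \Hom_I(\pi,\Omega)$ the following holds: if $V \subseteq E_\psi$ is a subrepresentation that surjects onto $\pi$, then $V \cap \Omega$ is not finitely generated, and so $V$ has infinite length.

In particular, $G$ has a finitely generated admissible representation that contains an infinite strictly increasing chain of subrepresentations.
\end{thm}

\begin{proof}
For $m \geqslant 1$ put $X_m \defeq \Omega[\fn^m]$. As in the proof of Proposition \ref{propDefect}, this representation has a finite filtration whose graded pieces embed in $\pi$. Hence $\delta(X_m) \leqslant f < 3f = \delta(\Omega)$, and $X_m$ is a proper subrepresentation of $\Omega$. By Lemma \ref{lmmHecke}(ii), the union of the $X_m$ is $\Omega$. So every finitely generated subrepresentation of $\Omega$ lies in some $X_m$.

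By Proposition \ref{propNull}, the countable union $\bigcup_m S_{X_m}$ has measure zero. Let $\psi$ lie outside it, and let $V \subseteq E_\psi$ surject onto $\pi$. By Lemma \ref{lmmSplit}, the representation $V \cap \Omega$ lies in no $X_m$. It is therefore not finitely generated, and the increasing chain $(V \cap X_m)_m$ does not stabilize.

For the last statement, recall from Theorem \ref{thmHW} that $\pi$ is finitely generated. Take for $V$ the subrepresentation generated by lifts of finitely many generators. It is admissible because $E_\psi$ is.
\end{proof}

\subsection{Second main result: split reductive groups}

We pass to other groups by parabolic induction. The following lemma is standard, and we include its short proof.

\begin{lmm}\label{lmmInduction}
Let $G'$ be the group of $F$-points of a connected reductive group, and let $P$ be a parabolic subgroup with Levi subgroup $M$. Let $W$ be a finitely generated representation of $M$ on which the centre of $M$ acts trivially. Then $\Ind_P^{G'} W$ is finitely generated.
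\end{lmm}

\begin{proof}
Let $\overline{N}$ be the unipotent radical of the opposite parabolic subgroup. The functions supported in $P\overline{N}$ form a subspace $C_c^\infty(\overline{N},k) \otimes W$. This subspace generates $\Ind_P^{G'} W$, because the translates of the open cell cover the profinite set $P \backslash G'$.

Choose a compact open subgroup $N_0 \subseteq \overline{N}$ and generators $w_1, \dots, w_l$ of $W$. Let $\Sigma$ be the subrepresentation generated by the functions $1_{N_0} \otimes w_i$. A central element $z \in M$ sends $1_{N_0} \otimes w_i$ to $1_{zN_0z^{-1}} \otimes w_i$, and the groups $zN_0z^{-1}$ form a basis of neighbourhoods of the identity in $\overline{N}$. Translating by $\overline{N}$, we see that $\Sigma$ contains $C_c^\infty(\overline{N},k) \otimes w_i$.

The vectors $w$ such that $\Sigma$ contains $C_c^\infty(\overline{N},k) \otimes w$ form an $M$-subrepresentation of $W$. It contains the $w_i$, so it is all of $W$. Hence $\Sigma = \Ind_P^{G'} W$.
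\end{proof}

\begin{thm}\label{thmSplit}
Let $f \geqslant 2$, let $p$ be sufficiently large, and let $F$ be the unramified extension of $\qq_p$ of degree $f$. Let $\mathbf{G}$ be a split connected reductive group over $F$ that is not a torus. Over every field of characteristic $p$, the group $\mathbf{G}(F)$ has a finitely generated admissible representation of infinite length.
\end{thm}

\begin{proof}
Let $V$ be the finitely generated representation of $G$ over $k$ given by Theorem \ref{thmMain}. Choose a parabolic subgroup $P$ of $\mathbf{G}(F)$ whose Levi subgroup $M$ has semisimple rank $1$; if $\mathbf{G}$ itself has semisimple rank $1$, then $P = M = \mathbf{G}(F)$. The adjoint quotient gives an open homomorphism $M \to \PGL_2(F)$ that is trivial on the centre. Its image $\overline{M}$ contains $G$ as an open subgroup of finite index.

Let $W$ be the inflation to $M$ of $\Ind_G^{\overline{M}} V$. It is admissible and finitely generated. The representation $\Ind_P^{\mathbf{G}(F)} W$ is then admissible, and it is finitely generated by Lemma \ref{lmmInduction}. The three functors applied to $V$ are exact and faithful. So this representation contains an infinite strictly increasing chain of subrepresentations.

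Admissibility, finite generation and the existence of such a chain are preserved when we restrict scalars from $k$ to $\ff_p$. They are also preserved when we extend scalars from $\ff_p$ to an arbitrary field of characteristic $p$.
\end{proof}

\begin{rem}
For the groups in Theorem \ref{thmSplit}, a locally admissible representation need not be a union of subrepresentations of finite length, and a subrepresentation of a finitely generated admissible representation need not be finitely generated.

We have not treated ramified fields or small primes. We also leave open the case of $\GL_n(\qq_p)$ with $n \geqslant 3$, which cannot be reached by induction from $\GL_2(\qq_p)$.
\end{rem}

\end{document}
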